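# Growth conditions in the Butcher group, and a Fréchet Lie group without exponential function

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bogfjellmo and Schmeding showed that the Butcher group, with the topology of pointwise convergence, is a regular, analytic, exponential Lie group. We determine exactly which growth conditions of Fréchet or Silva type preserve these conclusions. Every such condition that defines a subgroup defines a regular analytic Lie group, and this group is exponential if and only if each of its elements is a square. There is a smallest exponential group of this kind, and it contains all Runge–Kutta methods. For general Hopf algebras the regularity statement fails: we construct a group of controlled characters with no exponential function, which solves a problem of Dahmen and Schmeding. The construction also gives an analytic Lie group without exponential function modelled on the Fréchet space of entire functions. Thus Milnor's regularity problem has a negative answer for Fréchet Lie groups.

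## 1. Introduction

Let $\mathcal T$ be the set of nonempty rooted trees and $|\tau|$ the number of vertices of $\tau$. The complex Butcher group is $G=\mathbb C^{\mathcal T}$ with product
$$(ab)(\tau)=\sum_s b(s)\,a(\tau\setminus s).$$
Here $s$ runs over the empty set and the subtrees containing the root. Functions on $\mathcal T$ are extended multiplicatively to forests, with value $1$ on the empty forest. The identity is the zero function.

A Lie group is *$C^0$-regular* if the equation $\eta'=\gamma.\eta$, $\eta(0)=1$, is solvable on $[0,1]$ for every continuous curve $\gamma$ in its Lie algebra, and $\eta(1)$ depends smoothly on $\gamma$. Milnor's *regularity* is the same requirement for smooth $\gamma$. It implies the existence of an exponential function.

### 1.1 Previous results

* Bogfjellmo and Schmeding [BS1] proved that $G$ and its real form are analytic, $C^0$-regular, exponential Baker–Campbell–Hausdorff (BCH) Lie groups, and that the symplectic elements form a Lie subgroup. They noted that the topology is too coarse to control growth of coefficients. The extension to all graded connected Hopf algebras is in [BDS].
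* The *tame* Butcher group, defined by $|a(\tau)|\le R^{|\tau|}$ for some $R$, contains all Runge–Kutta methods. It is a regular Lie group modelled on a Silva space, but it is not locally exponential [BS2].
* Dahmen and Schmeding [DS] constructed Lie groups of *controlled characters* of combinatorial Hopf algebras, for growth bounds depending on the degree. They proved $C^0$-regularity for a class including the Hopf algebra of rooted trees. They asked whether all controlled character groups are regular.
* Milnor's problem, in the form [N, Problems II.1, II.2], asks whether a Lie group on a complete model space must be regular, or at least have an exponential function. Han and Saluta [HS] recently gave counterexamples. Their non-regular group is modelled on $\mathbb C^{(\mathbb N)}$. Their group without exponential function is modelled on $C^\infty(S^1,\mathbb C^{(\mathbb N)})\times\mathbb R$. Neither space is Fréchet, and the second is not Silva.

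### 1.2 New results

A *graded set* is a set $\Sigma$ with degrees $|\sigma|\in\{1,2,\dots\}$ such that $\sum_\sigma 8^{-|\sigma|}<\infty$. There are at most $4^n$ rooted trees of order $n$, so $\mathcal T$ qualifies. Put $(\delta_zx)(\sigma)=z^{|\sigma|}x(\sigma)$. Absolute values and inequalities between functions are pointwise.

**Definition.** A *growth space* is a linear subspace $E\subseteq\mathbb C^\Sigma$ containing the unit vectors $e_\sigma$ such that:

1. if $x\in E$ and $|y|\le|\delta_2x|$, then $y\in E$;
2. $E$ is a Fréchet or Silva space on which the coordinates are continuous.

A Silva space is an inductive limit of a sequence of Banach spaces with compact inclusions. We write $E_{\mathbb C}=E$, and $E_{\mathbb R}$, $E_+$ for the real and the nonnegative elements. Examples are $\mathbb C^\Sigma$ and, for any $w>0$, the Silva space
$$E[w]=\{x:\ |x|\le\delta_Rw\text{ for some }R>0\}.$$

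A *partition* $p$ of a tree $\tau$ is a set of edges. Deleting them leaves a forest $\tau\setminus p$ of *pieces*. Contracting each piece to a vertex gives the *skeleton* $p_\tau$. Let $\ell(\tau)$ be the number of bijections from the vertices of $\tau$ to $\{1,\dots,|\tau|\}$ that increase away from the root. Define
$$\mathsf Pw(\tau)=\sum_p w(\tau\setminus p),\qquad \mathsf Lw(\tau)=\sum_p\ell(p_\tau)\,w(\tau\setminus p).$$

Let $u\circ v$ be the tree obtained by attaching the root of $v$ as a child of the root of $u$. The symplectic subgroup and its Lie algebra are
$$S=\{a: a(u\circ v)+a(v\circ u)=a(u)a(v)\ \ \forall u,v\},\qquad \mathfrak s=\{x: x(u\circ v)+x(v\circ u)=0\ \ \forall u,v\}.$$
Let $\tilde w(\tau)$ be the maximum of $w$ over all re-rootings of $\tau$. Call $E$ *root-invariant* if $w\in E_+$ implies $\tilde w\in E$.

**Theorem 1.** *Let $E\subseteq\mathbb C^{\mathcal T}$ be a growth space and $\mathbb K\in\{\mathbb R,\mathbb C\}$. Let $G_E$ be the set $E_{\mathbb K}$, regarded as a subset of $G$.*

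**(a)** *$G_E$ is a subgroup if and only if $\mathsf P(E_+)\subseteq E$. It is then a $\mathbb K$-analytic Lie group modelled on $E_{\mathbb K}$, and it is $C^0$-regular with analytic evolution map.*

**(b)** *If $G_E$ is a subgroup, the following are equivalent.*

* *(i) $\mathsf L(E_+)\subseteq E$.*
* *(ii) $\exp:E_{\mathbb K}\to G_E$ is an analytic diffeomorphism, and the BCH series converges to $\log(\exp x\exp y)$ for all $x,y\in E_{\mathbb K}$.*
* *(iii) The image of $\exp$ is a neighbourhood of the identity.*
* *(iv) Every element of $G_E$ is a square in $G_E$.*

**(c)** *If $G_E$ is a subgroup and $E$ is root-invariant, then $S\cap G_E$ is a closed split analytic Lie subgroup with Lie algebra $\mathfrak s\cap E_{\mathbb K}$. It is $C^0$-regular, and it is exponential whenever $G_E$ is.*

**Corollary 2.**

**(a)** *The group $G_{E[\ell]}$, defined by $|a(\tau)|\le R^{|\tau|}\ell(\tau)$ for some $R$, contains the tame group and has all the properties in Theorem 1(a)–(c). It is contained in every locally exponential group $G_E$.*

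**(b)** *Let $(M_n)$ be a positive log-convex sequence with $M_0=1$. The bounds $|a(\tau)|\le R^{|\tau|}M_{|\tau|}$ define a Lie group which is exponential if and only if $\inf_{n\ge1}(M_n/n!)^{1/n}>0$. For $M_n=(n!)^s$ this means $s\ge1$.*

Theorems A–D of [BS1] are the case $E=\mathbb C^{\mathcal T}$. For the spaces considered in [BS2, DS], the Lie structure and regularity in Theorem 1(a) were known. To my knowledge, the general form of (a), the criterion (b), and Corollary 2 are new, and (c) is new even for the tame group. A Gevrey threshold like the one in Corollary 2(b) is known for formal diffeomorphisms [BL].

The second theorem shows that automatic regularity does not extend to all Hopf algebras.

**Theorem 3.** *There is a graded connected Hopf algebra $\mathcal H=\mathbb R[\Sigma]$ of finite type with the following properties, for $\mathbb K$-valued characters $a$ and $\mathbb K\in\{\mathbb R,\mathbb C\}$.*

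**(a)** *The characters with $|a(\sigma)|^{1/|\sigma|}\to0$ form an analytic Lie group modelled on the Fréchet space of entire functions of one variable with coefficients in $\mathbb K$.*

**(b)** *The characters with $\sup_\sigma|a(\sigma)|^{1/|\sigma|}<\infty$ form an analytic Lie group modelled on the Silva space $\mathbb K\{z\}$ of convergent power series. It is the controlled character group of a control pair in the sense of [DS], with growth family $\omega_k(n)=k^n$.*

**(c)** *Some vector lies in both Lie algebras and generates a one-parameter subgroup in neither group. Hence neither group has an exponential function, and neither is regular.*

This solves the problem in [DS]. To my knowledge it gives the first non-regular Fréchet Lie group, and the first Silva Lie group without an exponential function.

**Ideas taken from elsewhere.** The formulas of Section 3 are standard; see [M, CHV]. Superfluous trees come from [SA]. Killing symmetrised products is Golod's method [G]. The use of Golod algebras against regularity, and the removal of time dependence by a semidirect product with translations, come from [HS]. Playing symmetrised products against ordered ones in Fréchet algebras goes back to Żelazko [Z]. The new ingredients in Theorem 3 are the quantitative Lemma 7 and the regrading in Lemma 8.

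## 2. Automatic analyticity

We use the following standard facts. Fréchet and Silva spaces are complete and barrelled, and sequentially continuous maps on them are continuous. The closed graph theorem holds for maps from Banach spaces into them. If $E$ is a growth space, then $E\times E$ is a growth space on $\Sigma\sqcup\Sigma$.

For $w\in E_+$ define the *box* $D(w)=\{x:|x|\le w\}$. For a continuous seminorm $q$ on $E$ put $\|x\|_q=\sum_\sigma|x(\sigma)|q(e_\sigma)$.

**Lemma 4.** *A function $x$ lies in $E$ if and only if all $\|x\|_q$ are finite. These seminorms define the topology of $E$. The bounded sets are the subsets of boxes, and on each box the topology is that of pointwise convergence.*

*Proof.* For $x\in E$, the map $\ell^\infty(\Sigma)\to E$, $m\mapsto m\cdot\delta_8x$, has closed graph, so it is continuous. Hence
$$q'(x)=\sup_\sigma 8^{|\sigma|}|x(\sigma)|q(e_\sigma)$$
is finite. It is a lower semicontinuous seminorm on a barrelled space, so it is continuous. With $C=\sum8^{-|\sigma|}$ we have $\|x\|_q\le Cq'(x)$.

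Conversely, if all $\|x\|_q$ are finite, then $\sum x(\sigma)e_\sigma$ converges absolutely in $E$. Its sum is $x$, and $q(x)\le\|x\|_q$.

If $B$ is bounded, then $w=\sup_{x\in B}|x|$ satisfies $\|w\|_q\le C\sup_Bq'<\infty$, so $w\in E_+$. Boxes are bounded for each $\|\cdot\|_q$. The last assertion follows by dominated convergence. ∎

In particular, $E$ is the complexification of $E_{\mathbb R}$. Also, a continuous map from a complex locally convex space into $E$ is holomorphic as soon as its coordinates are entire on each complex line. Indeed, Cauchy's formula on lines then holds coordinatewise, hence in $E$, and continuous Gâteaux-holomorphic maps are holomorphic [BoS].

Call $F:\mathbb C^\Sigma\to\mathbb C^{\Sigma'}$ *graded* if each coordinate $F_\sigma$ is a polynomial in finitely many variables and $F\delta_z=\delta_zF$ for all $z$. Then $\deg F_\sigma\le|\sigma|$.

**Proposition 5.** *Let $E,E'$ be growth spaces and $F$ a graded map with $F(E_{\mathbb R})\subseteq E'$. Then $F(E)\subseteq E'$, and $F:E\to E'$ is holomorphic and bounded on bounded sets.*

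*Proof.* We begin with a claim. Let $\Omega$ be a probability space and let $f:\Omega\to E'$ have measurable coordinates. Suppose that $|f(\xi)|\le M$ for all $\xi$, where $M:\Sigma'\to[0,\infty)$, and that for some constant $C$,
$$\int_\Omega\log\frac{M(\sigma)}{|f(\xi)(\sigma)|}\,d\xi\le C|\sigma|\qquad\text{whenever }M(\sigma)>0.\tag{1}$$
Then $M\in E'$.

Suppose not. By Lemma 4 there are a seminorm $q$ and an infinite set $I$ on which $M(\sigma)q(e_\sigma)\ge8^{-|\sigma|}$. Apply Fatou's lemma along $I$ to the nonnegative integrands of (1), divided by $|\sigma|$. This gives $\xi$ and $R$ with $M(\sigma)\le R^{|\sigma|}|f(\xi)(\sigma)|$ for infinitely many $\sigma\in I$. Then $\|\delta_{8R}f(\xi)\|_q=\infty$, a contradiction.

*Step 1: $F(E)\subseteq E'$.* Let $x,y\in E_{\mathbb R}$. Take $\Omega=[-1,1]$, $f(\xi)=F(x+\xi y)$ and $M(\sigma)=\max_{|z|\le1}|F_\sigma(x+zy)|$. Treating $|\alpha|\le2$ and $|\alpha|>2$ separately gives
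$$\log(1+|\alpha|)-\tfrac12\int_{-1}^1\log|\xi-\alpha|\,d\xi\le1+\log3\qquad(\alpha\in\mathbb C).$$
Factoring $z\mapsto F_\sigma(x+zy)$ into at most $|\sigma|$ linear factors now gives (1). So $M\in E'$, and hence $F(x+iy)\in E'$.

*Step 2: boxes are mapped into boxes.* Let $w\in E_+$. Take $\Omega=(S^1)^\Sigma$ with Haar measure, $f(\zeta)=F(\zeta w)$ and $M(\sigma)=\max_{D(w)}|F_\sigma|$.

If $M(\sigma)>0$, the function $u(\zeta)=\log(|F_\sigma(\zeta w)|/M(\sigma))$ depends on finitely many variables and is subharmonic in each. It is nonpositive on the closed unit polydisc and vanishes at some point $\zeta^0$ of it. By homogeneity, $u(\delta_{1/8}\zeta^0)=-|\sigma|\log8$. The product Poisson kernel at $\delta_{1/8}\zeta^0$ is at least
$$c=\prod_{\rho\in\Sigma}\frac{1-8^{-|\rho|}}{1+8^{-|\rho|}}>0.$$
Since $u\le0$, the Poisson inequality gives $-|\sigma|\log8\le c\int_\Omega u$. This is (1), so $M\in E'$.

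Finally, a convergent sequence in $E$ lies in a box. Its image lies in a box and converges pointwise, hence in $E'$. So $F$ is continuous, and therefore holomorphic. ∎

## 3. Formulas in the Butcher group

For a vertex $v$ of $\tau$, let $\tau_v$ be the subtree formed by $v$ and its descendants. We recall the following from [BS1]. Inversion and the Lie bracket are
$$a^{-1}(\tau)=\sum_p(-1)^{|p_\tau|}a(\tau\setminus p),\tag{2}$$
$$[x,y](\tau)=\sum_{v\ne\mathrm{root}}\big(x(\tau_v)y(\tau\setminus\tau_v)-y(\tau_v)x(\tau\setminus\tau_v)\big).\tag{3}$$
The equation $\eta'=\gamma.\eta$ reads
$$\eta'(\tau)=\gamma(\tau)+\sum_{v\ne\mathrm{root}}\gamma(\tau_v)\,\eta(\tau\setminus\tau_v).$$
The map $\exp:\mathbb C^{\mathcal T}\to G$ is bijective, $S$ is a closed subgroup, and $\exp\mathfrak s=S$.

Restriction to trees of order at most $n$ gives finite-dimensional nilpotent quotients of $G$. Lie-theoretic identities can be checked in these quotients.

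Iterating the integral form of the evolution equation gives its solution:
$$\eta_\gamma(t)(\tau)=\sum_p\int_{\Delta_p(t)}\prod_{\theta\in\tau\setminus p}\gamma(t_\theta)(\theta)\,dt_\theta .\tag{4}$$
Here $\Delta_p(t)$ consists of the families of times $t_\theta\in[0,t]$ that increase away from the root of $p_\tau$. Taking $\gamma$ constant shows that $\exp$ is graded.

Let $s_j(\theta)$ count the surjections from the vertices of $\theta$ onto $\{1,\dots,j\}$ that strictly increase away from the root. By induction on $m$, the power $a^m(\tau)$ is the sum of $a(\tau\setminus p)$ over all partitions $p$ and all strictly increasing maps $p_\tau\to\{1,\dots,m\}$. Thus
$$a^m(\tau)=\sum_p\sum_j s_j(p_\tau)\binom mj a(\tau\setminus p).$$
Both sides are polynomials in $m$, because $a^m=\exp(m\log a)$. Differentiating at $m=0$ gives
$$\log a(\tau)=\sum_p\sum_j\frac{(-1)^{j-1}}{j}s_j(p_\tau)\,a(\tau\setminus p).$$
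So $\log$ is graded. Each surjection counted by some $s_j(\theta)$ arises from an increasing bijective labelling by merging runs of consecutive labels. Hence $\sum_js_j(\theta)\le2^{|\theta|}\ell(\theta)$, and
$$|\log a|\le\delta_2\,\mathsf L|a|.\tag{5}$$

**Lemma 6.** *Let $p$ be a partition of $\tau$. Let $C$ be a path starting at the root, and let $\tau/C$ be obtained by contracting it. Then*
$$\ell(p_\tau)\prod_{\theta\in\tau\setminus p}\ell(\theta)\le\ell(\tau),\qquad \ell(\tau/C)\le\ell(\tau)\le2^{|\tau|}\ell(\tau/C).$$

*Proof.* List the pieces in an increasing order, and list the vertices within each piece in an increasing order. Different choices give different increasing labellings of $\tau$. This proves the first inequality. Labelling $C$ first proves the second. For the third, an increasing labelling is determined by the set of labels on $C$ and the relative order of the other vertices. ∎

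## 4. Proofs of Theorem 1 and Corollary 2

### Part (a)

If $w\in E_+$, then $-w\in G_E$, and its inverse is $\mathsf Pw$ by (2). So the condition is necessary. Conversely, $|a|,|b|\le w$ implies $|ab|\le w+\mathsf Pw$ and $|a^{-1}|\le\mathsf Pw$. So it is sufficient.

Assume the condition holds. Multiplication, inversion and $\mathsf P$ are graded and have real coefficients. By Proposition 5 they are holomorphic for the topology of $E$, so $G_E$ is a $\mathbb K$-analytic Lie group. The inclusion into $G$ is a smooth homomorphism, so the bracket is (3).

For $\gamma\in C([0,1],E)$ put $m_\gamma(\tau)=\int_0^1|\gamma(t)(\tau)|\,dt$. Then $\|m_\gamma\|_q=\int_0^1\|\gamma(t)\|_q\,dt$. Hence $m_\gamma\in E_+$, and $m_\gamma\to0$ as $\gamma\to0$. Expand the products in (4) and enlarge each domain of integration to a cube. This gives
$$|\eta_\gamma(t)|\le\mathsf Pm_\gamma,\qquad|\eta_{\gamma+\beta}(t)-\eta_\gamma(t)|\le\mathsf P(m_\gamma+m_\beta)-\mathsf Pm_\gamma .$$

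By the first bound and Lemma 4, $\eta_\gamma$ is a continuous curve in $E$. The identity $\eta_\gamma(t)=\int_0^t\gamma(s).\eta_\gamma(s)\,ds$ holds coordinatewise, and its integrand is continuous in $E$. So $\eta_\gamma$ is a $C^1$ solution in $E$.

By the second bound and the continuity of $\mathsf P$, the map $\gamma\mapsto\eta_\gamma(1)$ is continuous. Its coordinates are polynomials in $\gamma$, so it is holomorphic. It sends real curves to real points, which settles the real case too.

### Part (b)

**(i)⇒(ii).** By (5) and Proposition 5, $\log:E\to E$ is holomorphic. It preserves real points and inverts $\exp$. The map $z\mapsto\log(\exp(zx)\exp(zy))$ is entire with values in $E$, so its Taylor series converges at $z=1$. This is the BCH series, as one sees in the nilpotent quotients.

**(ii)⇒(iii)** is immediate.

**(iii)⇒(iv).** For $a\in G_E$ we have $\delta_ta\to0$ as $t\downarrow0$, by Lemma 4. So $\delta_ta=\exp x$ for some $t>0$ and $x\in E_{\mathbb K}$. Then $a$ is the square of $\exp(\frac12\delta_{1/t}x)$.

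**(iv)⇒(i).** Fix $w\in E_+$.

*Step 1: a bound for iterated brackets.* The unique square root in $G$ is given by the graded map $\sqrt a=\exp(\frac12\log a)$. By (iv) it maps $E_{\mathbb R}$ into $E$. By Proposition 5, the map
$$\Phi(x,y)=\sqrt{\exp(y)\exp(2x)}\;\exp(-x)$$
sends bounded subsets of $E\times E$ to bounded subsets of $E$.

Put $g=\exp x$ and $h_\varepsilon=\Phi(x,\varepsilon y)$. Then $h_0$ is the identity and $h_\varepsilon\cdot gh_\varepsilon g^{-1}=\exp(\varepsilon y)$. Differentiating gives
$$\partial_\varepsilon|_{0}\,\Phi(x,\varepsilon y)=(1+e^{\operatorname{ad}x})^{-1}y=\sum_{m\ge0}c_m(\operatorname{ad}x)^my .$$
The sum is finite in each coordinate. The partial fraction expansion
$$\sum_mc_mz^m=\frac1{1+e^z}=\frac12-\sum_{j=1,3,5,\dots}\frac{2z}{z^2+j^2\pi^2}$$
shows that $|c_m|\ge\pi^{-m-1}$ for odd $m$.

Choose $W_0\in E_+$ with $|\Phi(zw,\varepsilon y)|\le W_0$ whenever $|z|\le\pi$, $|\varepsilon|\le1$ and $y\in D(\mathsf Pw)$. Cauchy's estimate for the coefficient of $z^m\varepsilon$ gives $|(\operatorname{ad}w)^my|\le\pi W_0$ for odd $m$. Applying the continuous linear map $\operatorname{ad}w$ once more covers even $m\ge2$. So there is $W\in E_+$ with
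$$|(\operatorname{ad}w)^my|\le W\qquad\text{for all }m\ge0,\ y\in D(\mathsf Pw).\tag{6}$$

*Step 2: removing the cancellation in the bracket.* Fix $h$. Let $y$ equal $\mathsf Pw$ on trees of height exactly $h$, and $0$ elsewhere. By (3) and induction, each $(\operatorname{ad}w)^my$ vanishes on trees of height less than $h$.

If $\tau$ has height at most $h$ and $v$ is not its root, then $\tau_v$ has height less than $h$. So all negative terms in (3) vanish, and
$$\big((\operatorname{ad}w)^my\big)(\tau)=\sum_{v\ne\mathrm{root}}w(\tau_v)\,\big((\operatorname{ad}w)^{m-1}y\big)(\tau\setminus\tau_v).$$
Iterating removes $m$ pieces, each after all its descendants. For a given partition $p'$ there are $\ell(p'_\tau)$ possible orders of removal. Writing $\theta_0$ for the piece containing the root, we obtain
$$\big((\operatorname{ad}w)^my\big)(\tau)=\sum_{\#p'=m}\ell(p'_\tau)\,y(\theta_0)\prod_{\theta\in\tau\setminus p',\ \theta\ne\theta_0}w(\theta).\tag{7}$$
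Every term is nonnegative.

*Step 3: comparison with an arbitrary partition.* Let $p$ be a partition of any tree $\tau$, and let $h$ be the height of $\tau$. Choose a longest path from the root, and obtain $p'$ from $p$ by discarding the edges on that path.

The root piece $\theta_0$ of $p'$ has height $h$. It is the union of the pieces of $p$ that meet the path. So $y(\theta_0)=\mathsf Pw(\theta_0)$ is at least the product of $w$ over those pieces. Moreover, $p'_\tau$ arises from $p_\tau$ by contracting a path from the root. Lemma 6, (7) and (6) now give
$$\ell(p_\tau)\,w(\tau\setminus p)\le2^{|\tau|}W(\tau).$$
There are fewer than $2^{|\tau|}$ partitions, so $\mathsf Lw\le\delta_4W\in E$.

### Part (c)

For an unrooted tree $T$, let $T^r$ denote $T$ rooted at $r$. Call $T$ *superfluous* if $T^r\cong T^{r'}$ for two vertices at odd distance. An automorphism then exchanges the two colour classes of $T$, so every vertex $r$ has such a partner $r'$. Let $\mathcal R\subset\mathcal T$ contain exactly one rooting of each non-superfluous tree.

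The equations of $\mathfrak s$ say that $x(T^r)=-x(T^{r'})$ for adjacent $r,r'$. So restriction $\mathfrak s\to\mathbb C^{\mathcal R}$ is bijective. We have $S=\exp\mathfrak s$, and $\exp(x)(\tau)-x(\tau)$ depends only on smaller trees. By induction on the order, restriction $S\to\mathbb C^{\mathcal R}$ is also bijective. For $x\in\mathbb C^{\mathcal T}$, let $\Psi(x)$ be the element of $S$ that agrees with $x$ on $\mathcal R$.

Let $r_0,\dots,r_j$ be a path in $T$. Deleting its $i$th edge leaves trees $u_i$ and $v_i$, rooted at $r_{i-1}$ and $r_i$. For $a\in S$, telescoping gives
$$a(T^{r_0})-(-1)^ja(T^{r_j})=\sum_{i=1}^j(-1)^{i-1}a(u_i)a(v_i).\tag{8}$$
If $T$ is not superfluous, choose $r_j$ with $T^{r_j}\in\mathcal R$. Otherwise choose a partner of $r_0$, so that the left side is $2a(T^{r_0})$. In both cases (8) computes $\Psi(x)(T^{r_0})$ recursively. In particular, $\Psi$ is graded with real coefficients.

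Let $x\in E$ and $w=|x|$. The function $V=\mathsf P\tilde w\in E$ does not depend on the root, dominates $\tilde w$, and satisfies $V(u)V(v)\le V(u\circ v)$. The sizes $|u_i|$ in (8) are distinct. Induction therefore gives
$$|\Psi(x)(\tau)|\le\kappa_{|\tau|}V(\tau),\qquad\text{where }\kappa_n=1+\sum_{i=1}^{n-1}\kappa_i\kappa_{n-i}.$$
The partial sums $t_m=\sum_{n\le m}\kappa_n5^{-n}$ satisfy $t_{m+1}\le\frac14+t_m^2$. Hence $t_m\le\frac12$ and $\kappa_n\le5^n$. Thus $\Psi(E)\subseteq E$, and $\Psi$ is holomorphic on $E$ by Proposition 5.

Since $\Psi(x)$ depends only on $x|_{\mathcal R}$, the maps $x\mapsto x\mp1_{\mathcal T\setminus\mathcal R}\Psi(x)$ are mutually inverse analytic maps of $E_{\mathbb K}$. The first sends $S\cap G_E$ onto the complemented subspace of functions supported on $\mathcal R$. This is a global submanifold chart.

Differentiating the equations of $S$ shows that the Lie algebra lies in $\mathfrak s\cap E_{\mathbb K}$. The curves $\exp(tx)$ give the reverse inclusion. The evolution of an $\mathfrak s$-valued curve stays in $S$, because this holds in every nilpotent quotient and $S$ is closed. So $C^0$-regularity is inherited from $G_E$. Exponentiality is inherited because $\log S=\mathfrak s$. ∎

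### Proof of Corollary 2

The operators $\mathsf P\le\mathsf L$ are monotone on nonnegative functions and commute with $\delta_R$. For $E[w]$ it therefore suffices to test them on $w$.

(a) Lemma 6 gives $\mathsf L\ell\le\delta_2\ell$. Contracting the path between two roots gives $\tilde\ell\le\delta_2\ell$, again by Lemma 6. So all parts of Theorem 1 apply. The tame group is contained in $G_{E[\ell]}$ because $\ell\ge1$.

If $G_E$ is locally exponential, then $\ell=\mathsf Le_\bullet\in E$, where $\bullet$ is the one-vertex tree. Hence $E[\ell]\subseteq E$.

(b) The ratios $\mu_j=M_j/M_{j-1}$ are nondecreasing. So $M_mM_n\le M_{m+n}$, and Theorem 1(a) applies. The tree with $n-1$ leaves attached to its root has $\ell=(n-1)!$, so the stated condition is necessary by (a).

For sufficiency, let a partition have pieces of sizes $n_1,\dots,n_k$ with sum $n$. The product $\prod_i\mu_2\cdots\mu_{n_i}$ has $n-k$ factors, and its $j$th factor is at most $\mu_{k+j}$. Hence $M_k\prod_iM_{n_i}\le M_1^kM_n$. Together with $\ell(p_\tau)\le k!\le R^kM_k$, this gives condition (i) of Theorem 1(b). ∎

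## 5. Proof of Theorem 3

We construct finite-dimensional nilpotent groups whose group operations obey a uniform bound, while their exponential functions obey no uniform bound.

We use the Golod–Shafarevich theorem [GS, E] in the following form. Let an ideal of $\mathbb R\langle x_1,x_2\rangle$ be generated by homogeneous elements of degree at least $2$, with at most $r_n$ of them in degree $n$. If $\sum_nr_n\alpha^n<2\alpha-1$ for some $\alpha\in(0,1)$, then the quotient is infinite-dimensional. Being generated in degree one, it is then nonzero in every degree.

### 5.1 An algebra

Given a function $\varphi$ on the positive integers, call a tuple $(n_1,\dots,n_m)$ with sum $n$ *balanced* if
$$n\varphi(n)-\sum_jn_j\varphi(n_j)\le2n.$$
Write $\operatorname{Sym}(b_1,\dots,b_m)=\sum_{\pi}b_{\pi(1)}\cdots b_{\pi(m)}$, summed over all permutations.

**Lemma 7.** *For each integer $K\ge2$ there are a finite-dimensional graded real associative algebra $A=A_1\oplus\dots\oplus A_k$ and a function $\varphi$ such that:*

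1. *$A$ is generated by $A_1$, $A_k\ne0$, $\varphi(1)=0$ and $\varphi(k)=K$;*
2. *all tuples of length one or two are balanced;*
3. *$\operatorname{Sym}(b_1,\dots,b_m)=0$ for homogeneous $b_j$ whose tuple of degrees is unbalanced.*

*Proof.* Choose $0<\beta<\frac12<\alpha<1$ so close to $\frac12$ that $\rho=\alpha\beta^{-(1-1/K)}<1$. Put
$$Z=\prod_{m\ge1}(1-\beta^m)^{-2^m}<\infty.$$
This is the generating function, evaluated at $\beta$, of finite multisets of nonempty words in two letters, counted by total length. So at most $Z\beta^{-s}$ such multisets have total length at most $s$.

Set $N_0=1$. For $i=1,\dots,K$ choose an integer $N_i\ge KN_{i-1}$ so large that
$$Z\sum_{n\ge N_i}(n+1)^{2^{N_{i-1}}}\rho^n<\frac{2\alpha-1}K.\tag{9}$$
Let $\varphi(n)=\max\{i\le K:N_i\le n\}$ and $k=N_K$.

Consider a tuple with sum $n$, and let $i=\varphi(n)$. If $i=0$, the tuple is balanced. If $i\ge1$, call an entry *short* when it is less than $N_{i-1}$. Every other entry has $\varphi(n_j)\ge i-1$. Therefore
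$$\sum_jn_j\big(\varphi(n)-\varphi(n_j)\big)\le n+K\sum_{n_j\text{ short}}n_j.$$
So in an unbalanced tuple the short entries sum to more than $n/K$. Since $n\ge KN_{i-1}\ge2N_{i-1}$, a pair has at most one short entry, and that entry is less than $n/K$. Tuples of length one are trivially balanced. This proves property 2.

On $\mathbb R\langle x_1,x_2\rangle$ impose one relation $\operatorname{Sym}(w_1,\dots,w_m)=0$ for each multiset of nonempty words whose lengths are unbalanced. We count the relations of degree $n$, where $\varphi(n)=i\ge1$.

There are fewer than $2^{N_{i-1}}$ short words, each with multiplicity at most $n$. The remaining words have total length less than $(1-1/K)n$. Hence
$$r_n\le(n+1)^{2^{N_{i-1}}}Z\beta^{-(1-1/K)n}.$$
By (9), $\sum_nr_n\alpha^n<2\alpha-1$. So the quotient is nonzero in degree $k$. Let $A$ be its positive-degree part modulo all degrees above $k$. Property 1 holds, and property 3 follows by multilinearity. ∎

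### 5.2 A finite-dimensional group

For a finite graded set $\Gamma$ and $x\in\mathbb C^\Gamma$, put $\nu(x)=\max_{\sigma\in\Gamma}|x(\sigma)|^{1/|\sigma|}$.

**Lemma 8.** *For each $K\ge2$ there is a finite set $\Sigma_K$ with the following property. For every sufficiently large integer $d$, there are a grading of $\Sigma_K$ with all degrees at least $d$, and a group law on $U_K=\mathbb C^{\Sigma_K}$ with identity $0$, such that:*

1. *multiplication and inversion are graded maps with real coefficients;*
2. *in the $\sigma$-coordinate of either operation, the absolute values of the coefficients sum to at most $8^{|\sigma|}$;*
3. *some real tangent vector $X_K$ at $0$ has $\nu(X_K)\le1$ and $\nu(\exp X_K)\ge2^{K/2-1}$.*

*Proof.* Take $A,k,\varphi$ from Lemma 7, and fix a homogeneous basis of $A$.

*A path.* For $\gamma\in L^1([0,1],A_1)$ put
$$I(\gamma)=\int_{0<t_1<\dots<t_k<1}\gamma(t_1)\cdots\gamma(t_k)\,dt_1\cdots dt_k\in A_k.$$
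Choose $v_1,\dots,v_k\in A_1$ with $v_1\cdots v_k\ne0$. If $\gamma=k\xi_jv_j$ on $((j-1)/k,j/k)$, then $I(\gamma)$ is a polynomial in $\xi_1,\dots,\xi_k$. Its coefficient of $\xi_1\cdots\xi_k$ is $v_1\cdots v_k$, so $I$ is not identically zero.

Since $I$ is continuous on $L^1$, there is a real polynomial $\gamma\in A_1[t]$ with $I(\gamma)\ne0$. Scale $\gamma$ so that all its coefficients in the chosen basis have absolute value at most $1$. Fix an integer $r\ge\max(1,\deg\gamma)$.

*The group.* The algebra $B=\bigoplus_{n=1}^kA_n\otimes_{\mathbb R}\mathbb C[t]_{\le rn}$ is finite-dimensional, nilpotent and invariant under translations of $t$. Let $U_K=(1+B)\rtimes\mathbb C$, with
$$(f,s)(g,s')=\big(f(t)g(t+s),\,s+s'\big),\qquad(f,s)^{-1}=\big(f(t-s)^{-1},\,-s\big).$$
Write $f=1+y$ with $y=\sum y_{b,i}\,b\,t^i$, where $b$ runs over the basis and $0\le i\le r\deg b$. Let $\Sigma_K$ index the coordinates $s$ and $y_{b,i}$. Both operations are real polynomial maps. Let $C_0$ bound the sum of the absolute values of the coefficients in each of their coordinates.

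Consider a monomial occurring in the $(b,i)$-coordinate of either operation. Apart from a power of $s$, it is a product of variables belonging to basis elements $b_1,\dots,b_m$ with $\sum_j\deg b_j=\deg b$. *The tuple $(\deg b_j)$ is balanced.* For multiplication this holds because $m\le2$. For inversion, write $y=\sum_by_b(t)\,b$ with scalar polynomials $y_b$. Then $f^{-1}=\sum_m(-y)^m$ and
$$y^m=\frac1{m!}\sum_{b_1,\dots,b_m}y_{b_1}\cdots y_{b_m}\operatorname{Sym}(b_1,\dots,b_m),$$
so the unbalanced terms vanish by Lemma 7.

*The grading.* Nothing so far depends on $d$. For $\deg b=n$, assign the degrees
$$|s|=d,\qquad|(b,i)|=d(2rn-i)\ge drn.$$
These degrees add under multiplication in $B$. Translation contributes multiples of $s^{j-i}y_{b,j}$ to the $(b,i)$-coordinate, and these have degree $d(2rn-i)$. So both operations are graded.

*Rescaling.* Put $\lambda=2^{dr}$. Identify $U_K$ with $\mathbb C^{\Sigma_K}$ using the coordinates $s$ and
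$$x_{b,i}=\lambda^{n\varphi(n)}y_{b,i}\qquad(n=\deg b).$$
In the $(b,i)$-coordinate, this multiplies the coefficient of a monomial with tuple $(n_j)$ by
$$\lambda^{n\varphi(n)-\sum_jn_j\varphi(n_j)}\le\lambda^{2n}=4^{drn}\le4^{|(b,i)|}.$$
So properties 1 and 2 hold once $2^d\ge C_0$.

*The exponential.* Let $X_K=(\gamma,1)$. Since $\varphi(1)=0$, we have $\nu(X_K)\le1$. Its one-parameter subgroup has the form $(f_s,s)$, where
$$\partial_sf_s(t)=f_s(t)\gamma(t+s),\qquad f_0=1.$$
The $A_k$-component of $f_1(0)$ is therefore $I(\gamma)$.

Choose a basis element $b\in A_k$ whose coefficient $c$ in $I(\gamma)$ is nonzero. The coordinate $x_{b,0}$ has degree $2drk$, and its value at $\exp X_K$ is $c\,2^{drkK}$. If $2^{-d}\le|c|$, then
$$\nu(\exp X_K)\ge|c|^{1/(2drk)}\,2^{K/2}\ge2^{K/2-1}.\qquad∎$$

### 5.3 Assembling the groups

Apply Lemma 8 for $K=2,3,\dots$, with increasing integers $d_K\ge\sum_{J\le K}\#\Sigma_J$. Let $U=\mathbb C^\Sigma$ be the direct product of all the $U_K$ and of one additive group $\mathbb C$ in each degree $1,2,\dots$.

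The number of $\sigma\in\Sigma$ with $|\sigma|\le n$ lies between $n$ and $2n$. So $\Sigma$ is a graded set, and an enumeration by nondecreasing degree satisfies $m/2\le|\sigma_m|\le m$. The map $x\mapsto\sum_mx(\sigma_m)z^{m-1}$ therefore identifies the growth spaces
$$E_0=\{x:|x(\sigma)|^{1/|\sigma|}\to0\},\qquad E_\infty=E[1]$$
with the entire functions and with $\mathbb C\{z\}$, respectively.

The real polynomial functions on $U$ form a graded connected Hopf algebra $\mathcal H=\mathbb R[\Sigma]$ of finite type. Its complex character group is $U$. On every factor, properties 1 and 2 of Lemma 8 give
$$\nu(gh)\le8\max(\nu(g),\nu(h)),\qquad\nu(g^{-1})\le8\nu(g).$$
An element of $U$ lies in $E_0$ exactly when its values of $\nu$ on the factors tend to zero. It lies in $E_\infty$ exactly when they are bounded. So both sets are subgroups. By Proposition 5 they are complex analytic Lie groups, and their real points are real analytic Lie groups.

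The $\ell^1$-norm of coefficients is submultiplicative. Hence the coproduct and antipode of any monomial of degree $n$ have $\ell^1$-norm at most $8^n$. For $\omega_k(n)=k^n$, both maps are therefore bounded from the $\omega_{8k}$-weighted $\ell^1$-norm to the $\omega_k$-weighted one. This is the $\ell^1$-continuity required of a control pair in [DS], and the controlled character group is $(E_\infty)_{\mathbb K}$. This proves (a) and (b).

For (c), let $X$ have component $\delta_{2^{-K/4}}X_K$ on $U_K$ and component $0$ on the additive factors. Its $K$th component has $\nu\le2^{-K/4}$, so $X$ is a real vector in $E_0\subseteq E_\infty$.

Suppose $X$ generated a one-parameter subgroup $\eta$ in one of the groups. The projection to $U_K$ is a smooth homomorphism, and the dilations are automorphisms of $U_K$. So the $K$th component of $\eta(1)$ would be $\delta_{2^{-K/4}}\exp X_K$. But
$$\nu\big(\delta_{2^{-K/4}}\exp X_K\big)\ge2^{K/4-1}\longrightarrow\infty.$$
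Thus $\eta(1)\notin E_\infty$, a contradiction. ∎
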